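\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\title{Free actions on products of spheres of two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  For an odd prime $p$, the rank conjecture predicts that $(\Z/p)^r$
  can act freely on a product of spheres only if at least $r$ of the
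  factors have odd dimension. We prove this for
  $(S^m)^a \times (S^n)^b$, at every odd prime and for all $m$, $n$,
  $a$ and $b$, when the action on mod $p$ cohomology is trivial. When
  $m$ and $n$ are odd and $p \geq 5$, we prove it for all actions.

  The proof restricts the cochains of the space to a family of shifted
  cyclic subgroups. Each odd sphere of the lower dimension imposes one
  equation on the family. The remaining spheres are counted by a ghost
  argument for Tate complexes over a big Cohen--Macaulay algebra.
\end{abstract}

\section{Introduction}

\subsection*{Ranks and products of spheres}

Let $E = (\Z/p)^r$. The rank conjecture asserts that if $E$ acts freely
on a product of $k$ spheres, then $r \leq k$. For odd $p$ one expects
the stronger inequality $r \leq k_o$, where $k_o$ is the number of
odd-dimensional factors \cite{hanke}. Products of linear actions show
that this would be sharp.

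Heller proved $r \leq k$ for two spheres \cite{heller}. For any number
of spheres of a single dimension, Carlsson \cite{carlsson} and Browder
\cite{browder} treated homologically trivial actions, and
Adem--Browder removed that hypothesis at odd primes
\cite{adem-browder}. VandeBogert has recently proved the conjecture
for $p=2$ \cite{vandebogert}. For odd $p$ and unequal dimensions, the
closest earlier results that we know require something to be large.
Hanke proved $r \leq k_o$ when $p$ exceeds three times the dimension of
the product \cite{hanke}. Okutan--Yal\c{c}\i n proved $r \leq k$ for
homologically trivial actions when the dimensions are large compared
with their differences and with $k$ \cite{okutan-yalcin}.

We treat products in which two dimensions occur, with no condition of
either kind. Throughout, $p$ is an odd prime and $\F = \F_p$.
Cohomology has coefficients in $\F$ unless others are shown.

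\begin{thm}
  \label{thm:two}
  Let $X$ be a finite $E$-CW complex with the mod $p$ cohomology ring
  of $(S^m)^a \times (S^n)^b$, where $m,n \geq 1$, and let $k_o$ be the
  number of odd-dimensional factors. If $E$ acts trivially on
  $H^*(X)$, then some subgroup of rank at least $r - k_o$ has a fixed
  point. In particular, $r \leq k_o$ if the action is free.
\end{thm}

For odd spheres, the hypothesis on the action can be dropped except at
the prime $3$.

\begin{thm}
  \label{thm:odd}
  Let $X$ be a finite $E$-CW complex with the integral cohomology ring
  of $(S^m)^a \times (S^n)^b$, where $m<n$ are odd. If $p = 3$, assume
  that $E$ acts trivially on the indecomposable quotient of
  $H^n(X;\Z)$. Then some subgroup of rank at least $r-a-b$ has a fixed
  point. In particular, $r \leq a+b$ if the action is free.
\end{thm}

Even spheres of many different dimensions can also be inserted between
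the two odd dimensions.

\begin{thm}
  \label{thm:many}
  Let $X$ be a finite $E$-CW complex with the mod $p$ cohomology ring
  of
  \[
    (S^m)^a \times S^{e_1} \times \dots \times S^{e_l} \times (S^n)^b,
  \]
  where $a,b,l \geq 0$, the integers $0<m<n$ are odd, and the $e_i$ are
  even with $m < e_i < n/2$. If $E$ acts trivially on $H^*(X)$, then
  some subgroup of rank at least $r-a-b$ has a fixed point.
\end{thm}

These results fall short of the full conjecture. We do not treat three
or more odd dimensions. We also leave open nontrivial actions on
cohomology when even spheres are present, and the actions at $p=3$
excluded in Theorem~\ref{thm:odd}.

\subsection*{Equations and ghosts}

For a single odd dimension and a trivial action on cohomology, each
sphere has a transgression in $H^*(E)$. The transgressions give $k$
equations in $r$ variables, and one can compare these two numbers. A
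sphere of a second, larger dimension need not be transgressive. Its
attaching class has a component for each monomial of lower degree in
the smaller spheres, so there are too many equations to count in this
way.

We therefore count the two groups of spheres differently. The
transgressions of the $a$ small odd spheres cut out a family of shifted
cyclic subgroups of dimension at least $r-a$. On this family the
cochains of $X$ split in degrees below $n$. The top class of $X$ then
comes from a complex with $b+1$ split layers, however complicated the
attaching classes of the large spheres may be. If the action is free,
such a complex must have more layers than the dimension of the family.

The last step adapts to periodic complexes an argument of
Avramov--Iyengar--Neeman \cite{ain}, which combines the ghost lemma
with big Cohen--Macaulay modules. Shifted subgroups are due to Carlson
\cite{carlson}. Restriction to them does not preserve tensor products;
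see \cite{carlson-iyengar} for the related dependence of tensor
products on the coproduct of $\F E$. In \S\ref{sec:shifted} we show
that the discrepancy only multiplies the parameters of the subgroup by
$p$-th roots of unity in a nonreduced ring. Our equations involve only
the $p$-th powers of the parameters, so they are unaffected.

\section{Shifted subgroups}
\label{sec:shifted}

Fix a basis $g_1,\dots,g_r$ of $E$. Then
\[
  H^*(E) = S \otimes \Lambda(s_1,\dots,s_r), \qquad S = \F[t_1,\dots,t_r],
\]
where the $s_i$ form the dual basis and $t_i$ is the Bockstein of
$s_i$. For $\xi \in H^*(E)$, let $\bar\xi \in S$ be the result of
setting all $s_i$ equal to zero.

An \emph{$E$-complex} will mean an object of the bounded derived
category of $\F E$-modules with finite-dimensional cohomology. Tensor
products of $E$-complexes are over $\F$ and carry the diagonal action.
We use cohomological grading, and write $\tau_{\leq j}$ and
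$\tau_{<j}$ for the canonical truncations.

\begin{defn}
  A \emph{point} is a pair $(B,\alpha)$ consisting of a commutative
  $\F$-algebra $B$ and an element $\alpha \in B^r$. Put
  \[
    \Gamma_B = B[z]/(z^p), \qquad
    z_\alpha = \sum_i \alpha_i (g_i - 1) \in B[E].
  \]
  Note that $z_\alpha^p = 0$. For an $E$-complex $N$, we write
  $N_\alpha$ for $B \otimes N$, regarded as a complex of
  $\Gamma_B$-modules on which $z$ acts by $z_\alpha$.
\end{defn}

The functor $N \mapsto N_\alpha$ is exact and commutes with base change
in $B$. Every point is a base change of the \emph{universal point},
whose ring is the polynomial ring $P = \F[\alpha_1,\dots,\alpha_r]$. We
always regard $B$ as a $\Gamma_B$-module with $z=0$. Since $p$ is odd,
\[
  \Ext^*_{\Gamma_B}(B,B) = B[w] \otimes \Lambda(\theta),
  \qquad |\theta| = 1,\quad |w| = 2.
\]

\begin{lem}
  \label{lem:restriction}
  The ring homomorphism $\xi \mapsto \xi_\alpha$ from $H^*(E)$ to
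  $\Ext^*_{\Gamma_B}(B,B)$ sends $s_i$ to $\alpha_i\theta$ and $t_i$ to
  $\alpha_i^p w$. In particular, if $\xi$ has degree $2j$, then
  \[
    \xi_\alpha = \bar\xi(\alpha_1^p,\dots,\alpha_r^p)\,w^j.
  \]
\end{lem}

\begin{proof}
  Over a field, the first statement is the standard formula for
  restriction to a shifted cyclic subgroup \cite[\S5.8]{benson}. It
  holds over $P$ because $P$ embeds in a field, and it follows in
  general by base change. The second statement holds because
  $\theta^2=0$.
\end{proof}

\begin{lem}
  \label{lem:tensor}
  Given a point $(B,\alpha)$, define another by
  \[
    B' = B[E], \qquad \alpha' = (\alpha_1 g_1, \dots, \alpha_r g_r).
  \]
  For each $E$-complex $N'$ there is an exact functor
  $\Phi\colon \dD^-(\Gamma_{B'}) \to \dD^-(\Gamma_B)$ such that
  \[
    \Phi(N_{\alpha'}) \simeq (N \otimes N')_\alpha
  \]
  for every $E$-complex $N$. In particular, $\Phi(B') \simeq N'_\alpha$.
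\end{lem}

\begin{proof}
  Put $\Phi(M) = M \otimes^L_{B'} (B \otimes N')$, with $z$ acting by
  $z \otimes 1 + 1 \otimes z_\alpha$. The two summands commute and have
  zero $p$-th power, so this is an action of $\Gamma_B$. Represent $N$
  by a bounded complex. Then $N_{\alpha'}$ is bounded and degreewise
  free over $B'$, so $\Phi(N_{\alpha'})$ is the ordinary tensor product
  $B \otimes N \otimes N'$. On it, $z$ acts by
  \[
    \sum_i \alpha_i \bigl((g_i - 1) \otimes g_i + 1 \otimes (g_i - 1)\bigr)
    = \sum_i \alpha_i (g_i \otimes g_i - 1). \qedhere
  \]
\end{proof}

\section{Split complexes}

\begin{defn}
  Let $\ff \subset S$ be an ideal. A point $(B,\alpha)$ \emph{lies on
    $\ff$} if $f(\alpha_1^p,\dots,\alpha_r^p) = 0$ for all $f \in \ff$.
  An $E$-complex $N$ is \emph{$\ff$-split} if, for every point on
  $\ff$, the complex $N_\alpha$ is isomorphic in $\dD(\Gamma_B)$ to a
  finite direct sum of shifts of $B$.
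\end{defn}

It is essential here that $B$ is allowed to have nilpotent elements.

\begin{prop}
  \label{prop:split}
  Fix an ideal $\ff \subset S$.
  \begin{enumerate}
  \item The class of $\ff$-split complexes contains $\F$ and is closed
    under shifts, finite direct sums and tensor products.
  \item If $\xi \in H^j(E)$ satisfies $\xi_\alpha = 0$ at every point
    on $\ff$, then the cone of $\xi\colon \F[-j] \to \F$ is
    $\ff$-split. This applies when $j$ is even and $\bar\xi \in \ff$.
  \item If $L$ is $\ff$-split and $L \to N$ is surjective on cohomology
    in degrees less than $n$, then $\tau_{<n} N$ is $\ff$-split.
  \end{enumerate}
\end{prop}

\begin{proof}
  In (1), only tensor products need an argument. If $(B,\alpha)$ lies
  on $\ff$, then so does the point $(B',\alpha')$ of
  Lemma~\ref{lem:tensor}, because $(\alpha_i g_i)^p = \alpha_i^p$.
  Suppose that $N$ and $N'$ are $\ff$-split. Then $N_{\alpha'}$ is a
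  sum of shifts of $B'$. Hence $(N \otimes N')_\alpha$ is a sum of
  shifts of $N'_\alpha$, and so of $B$.

  Part (2) follows from exactness and Lemma~\ref{lem:restriction}.

  For (3), write $L_\alpha \simeq \bigoplus_j (B \otimes H^j(L))[-j]$,
  with $z$ acting by zero on each summand. Choose $\F$-linear sections
  of $H^j(L) \to H^j(N)$ for $j<n$. They give a map
  \[
    \bigoplus_{j<n} (B \otimes H^j(N))[-j] \to L_\alpha \to N_\alpha,
  \]
  where $z$ acts by zero on the source. This map factors through
  $\tau_{<n} N_\alpha$, and the factorization is a quasi-isomorphism.
\end{proof}

For a finite $E$-CW complex $X$, let $A$ denote its singular cochain
algebra. It defines an $E$-complex, and the cup product is a map
$A \otimes A \to A$ of $E$-complexes. A finite family of maps
$N_i \to A$ can therefore be multiplied to give a map
$\bigotimes N_i \to A$.

\begin{exam}
  \label{exam:bottom}
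  Suppose that $X$ is connected, that $H^j(X) = 0$ for $0<j<m$, and
  that $E$ acts trivially on $H^m(X)$. The triangle
  \[
    \F \to \tau_{\leq m} A \to H^m(X)[-m] \to \F[1]
  \]
  defines a linear map $f\colon H^m(X) \to H^{m+1}(E)$, which is the
  transgression up to sign. Pulling the triangle back along
  $u \in H^m(X)$ gives a complex $C(u)$, isomorphic to the cone of
  $f(u)$, with a map $C(u) \to A$ whose image on cohomology is spanned
  by $1$ and $u$. For a basis $u_1,\dots,u_a$ of $H^m(X)$, put
  \[
    K = C(u_1) \otimes \dots \otimes C(u_a).
  \]
  The image of $H^*(K) \to H^*(X)$ is the subalgebra generated by
  $H^m(X)$. If $m$ is odd, Proposition~\ref{prop:split} shows that $K$
  is $\ff$-split for the ideal $\ff$ generated by the elements
  $\overline{f(u_i)}$.
\end{exam}

\section{The Tate complex}

For a bounded complex $M$ of $\Gamma_B$-modules, let $T(M)$ be the
total complex of
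\[
  \cdots \xrightarrow{z^{p-1}} M \xrightarrow{z} M
  \xrightarrow{z^{p-1}} M \xrightarrow{z} \cdots.
\]
Only finitely many terms contribute to each degree. It follows that $T$
preserves quasi-isomorphisms and defines an exact functor
$\dD^b(\Gamma_B) \to \dD(B)$. We have
$T(B) = \bigoplus_{i \in \Z} B[i]$.

For an $E$-complex $N$, write $T_\alpha(N) = T(N_\alpha)$. At the
universal point this is a complex of free $P$-modules. Since $P$ has
finite global dimension, it is K-flat, and so are its base changes.
Thus $T_\alpha(N)$ commutes with derived base change in $B$.

For a subgroup $H \leq E$, let $I_H \subset P$ be the ideal generated
by the linear forms
\[
  \lambda_\chi = \sum_i \chi(g_i)\alpha_i,
\]
where $\chi\colon E \to \F$ runs over the homomorphisms vanishing on
$H$. The Krull dimension of $P/I_H$ is the rank of $H$.

\begin{lem}
  \label{lem:torsion}
  Let $X$ be a finite $E$-CW complex, and let $I \subset P$ be the
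  intersection of the ideals $I_H$ over its isotropy groups. For every
  point $(B,\alpha)$, some power of $I$ annihilates the identity of
  $T_\alpha(A)$ in $\dD(B)$.
\end{lem}

\begin{proof}
  The cellular cochains of $X$ form a bounded complex of finite sums of
  modules $\F[E/H]$, with $H$ an isotropy group. In an exact triangle,
  the product of the annihilators of two objects annihilates the third.
  It therefore suffices to show, at the universal point, that a power
  of $\lambda = \lambda_\chi$ is nullhomotopic on $T_\alpha(\F[E/H])$
  for each nonzero $\chi$ vanishing on $H$.

  Choose a basis $h_1,\dots,h_s$ of $E/H$ with $\chi(h_1) = 1$ and
  $\chi(h_j) = 0$ for $j>1$. Modulo the square of the augmentation
  ideal, $z_\alpha$ is a linear combination of the $h_j-1$ in which
  $h_1-1$ has coefficient $\lambda$. Hence
  $z_\alpha, h_2-1, \dots, h_s-1$ generate the algebra
  $P[\lambda^{-1}][E/H]$. Comparing ranks shows that it is the
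  polynomial algebra on these elements modulo their $p$-th powers. In
  particular, it is free over $\Gamma_{P[\lambda^{-1}]}$, so its Tate
  complex has a $2$-periodic contraction over $P[\lambda^{-1}]$.
  Clearing denominators gives the required nullhomotopy.
\end{proof}

\section{Ghosts}

A morphism in $\dD(B)$ is a \emph{ghost} if it is zero on cohomology.
We need two known results. The first is Kelly's ghost lemma
\cite{kelly}.

\begin{lem}
  \label{lem:ghost}
  Suppose that $W \in \dD(B)$ has a filtration with $d$ layers, each a
  direct sum of shifts of $B$. Then any morphism out of $W$ becomes zero
  after composition with $d$ ghosts.
\end{lem}

\begin{proof}
  After composition with one ghost, the morphism vanishes on the first
  layer, and so factors through the quotient by that layer. Now use
  induction on $d$.
\end{proof}

\begin{thm}[Hochster--Huneke \cite{hochster-huneke}]
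  \label{thm:hh}
  Let $R$ be an excellent local domain of characteristic $p$, and let
  $R^+$ be its integral closure in an algebraic closure of its fraction
  field. Then every system of parameters of $R$ is a regular sequence
  on $R^+$.
\end{thm}

All of our bounds come from the following estimate.

\begin{prop}
  \label{prop:main}
  Let $X$ be a finite $E$-CW complex whose top nonzero cohomology group
  $H^D(X)$ is one-dimensional. Let $\ff \subset S$ be generated by $h$
  homogeneous elements of positive degree, and let $L \to M \to A$ be
  maps of $E$-complexes. Suppose that
  \begin{enumerate}
  \item both $L$ and the cone $M/L$ are $\ff$-split, and
  \item a generator of $H^D(X)$ is a product of $b$ classes coming from
    $H^*(M)$ and any number of classes coming from $H^*(L)$.
  \end{enumerate}
  Then some subgroup of $E$ of rank at least $r-h-b$ has a fixed point.
\end{prop}

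\begin{proof}
  For a suitable $N$, put $W = L^{\otimes N} \otimes M^{\otimes b}$. By
  (2), the composite
  \[
    \varphi\colon W \to A \to \F[-D]
  \]
  of the product with the projection to top cohomology is nonzero on
  cohomology. The two-step filtration of $M$ gives $W$ a filtration
  with $b+1$ layers. The $j$-th layer is a sum of copies of
  \[
    L^{\otimes (N+b-j)} \otimes (M/L)^{\otimes j},
  \]
  and it is $\ff$-split by Proposition~\ref{prop:split}.

  We next choose a point on $\ff$. Let $\mm \subset P$ be the
  homogeneous maximal ideal, and let $\mathfrak p \subset \mm$ be a
  minimal prime over the ideal generated by the elements
  $f(\alpha_1^p,\dots,\alpha_r^p)$ for $f \in \ff$. By Krull's height
  theorem, the domain $R = (P/\mathfrak p)_\mm$ has dimension at least
  $r-h$. Take $B = R^+$, with $\alpha$ the image of the universal point.

  The morphism $T_\alpha(\varphi)$ is nonzero. Indeed, $B$ is integral
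  over $R$, so there is a map from $B$ to a field $\kappa$ which sends
  every $\alpha_i$ to zero. After derived base change to $\kappa$, the
  morphism $T_\alpha(\varphi)$ becomes the sum of all shifts of
  $\kappa \otimes \varphi$, which is nonzero on cohomology.

  Let $c$ be the largest rank of an isotropy group, and suppose for a
  contradiction that $r-h-c \geq b+1$. The ideal $I$ of
  Lemma~\ref{lem:torsion} satisfies $\dim R/IR \leq c$. Therefore $IR$
  contains elements $y_1,\dots,y_{b+1}$ which form part of a system of
  parameters of $R$. After replacing them by powers, we may assume that
  they annihilate the identity of $T_\alpha(A)$. They form a regular
  sequence on $B$ by Theorem~\ref{thm:hh}.

  Let $Q_0 = T_\alpha(\F[-D])$, which is a sum of shifts of $B$, and
  let $Q_j$ be the fiber of multiplication by $y_j$ on $Q_{j-1}$.
  Inductively, $H^*(Q_j)$ is a sum of copies of $B/(y_1,\dots,y_j)$.
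  Since $y_j$ is injective on $H^*(Q_{j-1})$, each map
  $Q_j \to Q_{j-1}$ is a ghost. Every map $T_\alpha(A) \to Q_{j-1}$ is
  annihilated by $y_j$, and so lifts to $Q_j$. Thus $T_\alpha(\varphi)$
  factors as
  \[
    T_\alpha(W) \to T_\alpha(A) \to Q_{b+1} \to Q_b \to \dots \to Q_0.
  \]
  But $T_\alpha(W)$ has $b+1$ layers, each a sum of shifts of $B$. By
  Lemma~\ref{lem:ghost} this composite is zero, a contradiction.
\end{proof}

\section{Even spheres}

To count only the odd spheres, we must show that the even generators
split without imposing further equations. In each of the two ranges
that we need, the reason is that these generators have square zero.
The following lemma is a form of a result of Carlson; compare
\cite[\S5.9]{benson}.

\begin{lem}
  \label{lem:annihilate}
  Let $C$ be the cone of a class $\xi \in H^*(E)$ of positive even
  degree. Then $\xi \otimes C = 0$.
\end{lem}

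\begin{proof}
  The cohomology of $C$ has a basis $1,u$, with $u$ of odd degree.
  Since $2$ is invertible, $C \otimes C$ has a symmetric summand
  $\Sym^2 C$, whose cohomology has basis $1 \otimes 1$ and
  $1 \otimes u + u \otimes 1$. The composite
  $\F \otimes C \to C \otimes C \to \Sym^2 C$ is therefore a
  quasi-isomorphism. So $\F \otimes C \to C \otimes C$ is a split
  monomorphism, and the preceding map $\xi \otimes C$ in its triangle
  is zero.
\end{proof}

\begin{prop}
  \label{prop:far}
  Under the hypotheses of Theorem~\ref{thm:many}, there is an ideal
  $\ff \subset S$, generated by $a$ homogeneous elements of positive
  degree, such that $\tau_{<n}A$ is $\ff$-split.
\end{prop}

\begin{proof}
  Let $u_1,\dots,u_a$ be the generators of degree $m$, and let
  $x_1,\dots,x_l$ be the even generators, so that $x_i^2=0$. Take $K$
  and $\ff$ from Example~\ref{exam:bottom}. Represent $K$ by a
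  finite-dimensional complex, and let $\eE = \End_\F(K)$, a
  differential graded algebra with $E$-action. The dual of $K$ is
  isomorphic to a shift of $K$, so the dual
  $\eE^\vee \simeq K \otimes K^\vee$ is $\ff$-split. By
  Lemma~\ref{lem:annihilate}, each $f(u_i)$ maps to zero in
  $H^*(E;\eE)$.

  The subcomplexes $\eE \otimes \tau_{\leq j}A$ for $j<n$ give a finite
  filtration of $\eE \otimes \tau_{<n}A$, and hence a spectral sequence
  \[
    H^i(E;\eE) \otimes H^j(X) \Rightarrow
    H^{i+j}(E;\eE \otimes \tau_{<n}A), \qquad 0 \leq j<n.
  \]
  We claim that all of its differentials vanish. Suppose that those
  before $d_\rho$ do. Then the same holds for every smaller truncation,
  whose spectral sequence maps injectively to this one through page
  $\rho$. The pairings
  $\tau_{\leq j}A \otimes \tau_{\leq j'}A \to \tau_{\leq j+j'}A$ show
  that $d_\rho$ satisfies the Leibniz rule on products of fiber degree
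  less than $n$. It is therefore enough to consider the classes
  $1 \otimes u_i$ and $1 \otimes x_i$.

  The only possible differential on $1 \otimes u_i$ is the image of
  $\pm f(u_i)$, which is zero. Since $2e_i<n$, the relation $x_i^2=0$
  gives
  \[
    2(1 \otimes x_i)\, d_\rho(1 \otimes x_i) = 0.
  \]
  The class $d_\rho(1 \otimes x_i)$ has fiber degree less than $e_i$,
  and multiplication by $x_i$ is injective on $H^{<e_i}(X)$. Hence
  $d_\rho(1 \otimes x_i) = 0$, which proves the claim.

  It follows that $1 \otimes x_i$ lifts to
  $H^{e_i}(E;\eE \otimes \tau_{\leq e_i}A)$. The adjoint of a lift is a
  map $\eE^\vee[-e_i] \to A$. On cohomology it takes
  $\mu \in H^0(\eE^\vee)$ to $\mu(1)x_i$. Since $1 \neq 0$ in
  $H^0(\eE)$, its image contains $x_i$. The product map
  \[
    K \otimes \bigotimes_{i=1}^l \bigl(\F \oplus \eE^\vee[-e_i]\bigr) \to A
  \]
  thus has $\ff$-split source and is surjective on cohomology in
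  degrees less than $n$. Proposition~\ref{prop:split}(3) finishes the
  proof.
\end{proof}

When the odd spheres lie below twice the even dimension, the Leibniz
rule no longer directly forces the transgressions of the even
generators to vanish. It does force their restrictions to all points
to vanish, and this is enough.

\begin{prop}
  \label{prop:near}
  Let $X$ be a finite $E$-CW complex with the mod $p$ cohomology ring
  of $(S^e)^l \times (S^n)^b$, where $e$ is even, $n$ is odd, and
  $e<n<2e$. If $E$ acts trivially on $H^*(X)$, then $\tau_{<n}A$ is
  $\ff$-split for $\ff = 0$.
\end{prop}

\begin{proof}
  Let $x_i$ and $v_j$ be the generators of degrees $e$ and $n$, with
  $x_i^2=0$. In the Serre spectral sequence of the Borel construction,
  the only nonzero rows below $2e$ are those numbered $0$, $e$ and $n$.
  Write
  \[
    d_{n-e+1}(v_j) = \sum_q \rho_{jq} x_q, \qquad d_{e+1}(x_i) = \omega_i.
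  \]
  The classes $\rho_{jq} \in H^*(E)$ have even degree, and the classes
  $\omega_i \in H^*(E)$ have odd degree. Note that $n-e+1 \leq e$. On
  page $e+1$, the bottom row is still $H^*(E)$, and row $e$ is the
  quotient of $H^*(E) \otimes H^e(X)$ by the submodule generated by the
  elements $\sum_q \rho_{jq}x_q$.

  The differential $d_{e+1}$ is well defined on this quotient, and
  $0 = d_{e+1}(x_i^2) = 2\omega_i x_i$ in it. Hence there are classes
  $c_{ij} \in H^*(E)$ of odd degree such that
  \[
    \sum_q \rho_{jq}\omega_q = 0, \qquad
    \delta_{iq}\omega_i = \sum_j c_{ij}\rho_{jq}.
  \]
  Restrict to the universal point. The images of $\omega_i$, $c_{ij}$
  and $\rho_{jq}$ have the forms $\omega_i'\theta$, $c_{ij}'\theta$ and
  $\rho_{jq}'$, where the primed elements lie in $P[w]$ and satisfy the
  same two equations. Consequently
  \[
    (\omega_i')^2 = \sum_q \delta_{iq}\omega_i'\omega_q'
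    = \sum_j c_{ij}' \sum_q \rho_{jq}'\omega_q' = 0.
  \]
  Since $P[w]$ is a domain, $\omega_i' = 0$. So $\omega_i$ restricts to
  zero at the universal point, and hence at every point.

  By Proposition~\ref{prop:split}, the complex $K = \bigotimes C(x_i)$
  of Example~\ref{exam:bottom} is $0$-split. It maps onto the cohomology
  of $A$ in degrees less than $n$, so $\tau_{<n}A$ is $0$-split as well.
\end{proof}

\begin{rmk}
  Some condition on the even generators is necessary. The image
  $(\Z/3)^2$ of the Heisenberg group in $PU(3)$ acts on
  $\mathbb{CP}^2$, and each nontrivial element has isolated fixed
  points. It therefore acts freely on the unit tangent bundle; compare
  \cite{grove-shankar}. The mod $3$ cohomology of this bundle is
  $\F_3[x]/(x^3) \otimes \Lambda(v)$, with $|x|=2$ and $|v|=3$, and it
  has only one odd generator.
\end{rmk}

\section{Nontrivial actions on cohomology}

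Following Adem--Browder \cite{adem-browder}, we will pass to the
subgroup which acts trivially on cohomology, and recover the lost rank
by showing that fewer generators need to be counted. The first lemma is
a variant of their estimate for integral representations. Let $J$ be
the augmentation ideal of $\F E$.

\begin{lem}
  \label{lem:lattice}
  Let $V$ be a $\Z E$-lattice, and suppose that the image of $E$ in
  $GL(V)$ has rank $s$. Then
  \[
    \dim J^i(V/pV) \geq (p-1-i)s \qquad\text{for } 0 \leq i \leq p-1.
  \]
\end{lem}

\begin{proof}
  Filter $V$ by pure sublattices with rationally irreducible quotients.
  The group acts on each quotient through a cyclic group, so at least
  $s$ of them are nontrivial. A nontrivial quotient is a projective
  $\Z[\zeta_p]$-module of rank one, and its reduction is the uniserial
  module $\F[z]/(z^{p-1})$. Finally, for a short exact sequence
  $0 \to N' \to N \to N'' \to 0$, the map $J^iN \to J^iN''$ is onto and
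  its kernel contains $J^iN'$.
\end{proof}

The second lemma uses the nonreduced points once more.

\begin{lem}
  \label{lem:square}
  Let $N$ be $\ff$-split, and let $(B,\alpha)$ lie on $\ff$. Then every
  element of $J^2$ acts on $N_\alpha$ as the zero morphism of
  $\dD(\Gamma_B)$.
\end{lem}

\begin{proof}
  For a complex $M$ of $\Gamma_B$-modules, let $z$ act on
  $M \oplus \epsilon M$ by $z+\epsilon$, where $\epsilon^2=0$. This
  extension defines a natural map $\vartheta\colon M \to M[1]$, which
  is $\pm\theta$ when $M$ is a shift of $B$.

  Fix $i$, and let $\beta \in B[\epsilon]^r$ be obtained from $\alpha$
  by adding $\epsilon$ to the $i$-th coordinate. Then
  $z_\beta = z_\alpha + \epsilon(g_i-1)$. Hence the connecting map of
  \[
    0 \to N_\alpha \xrightarrow{\epsilon} N_\beta \to N_\alpha \to 0
  \]
  is $(g_i-1)\vartheta$. The point $\beta$ lies on $\ff$, because
  $\epsilon^p=0$, so $N_\beta$ is a sum of shifts of $B[\epsilon]$. The
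  displayed sequence is the derived tensor product over $B[\epsilon]$
  of $N_\beta$ with $0 \to B \to B[\epsilon] \to B \to 0$. It therefore
  splits over $\Gamma_B$, and $(g_i-1)\vartheta = 0$.

  Now write $N_\alpha$ as a sum of shifts of $B$. The endomorphism
  $g_i-1$ becomes a matrix over $B[w] \otimes \Lambda(\theta)$ whose
  entries are annihilated by $\theta$, and hence are multiples of
  $\theta$. A product of two such matrices is zero. The elements
  $(g_i-1)(g_j-1)$ generate $J^2$, so the lemma follows.
\end{proof}

\section{Products of spheres}

It remains to apply Proposition~\ref{prop:main} to the complexes that
we have split.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
  Take $\ff$ from Proposition~\ref{prop:far}, and put $L = \tau_{<n}A$
  and $M = \tau_{\leq n}A$. Then $L$ is $\ff$-split. The cone $M/L$ is a
  shift of the trivial module $H^n(X)$, so it is also $\ff$-split. The
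  top class is the product of the $b$ generators of degree $n$ with
  generators of lower degree. Proposition~\ref{prop:main} applies with
  $h=a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
  In Theorem~\ref{thm:many}, we may take $m=1$ when $a=0$, and we may
  take $n$ arbitrarily large when $b=0$. That theorem therefore covers
  the cases where all factors have the same parity, where the smaller
  dimension is odd, and where the odd dimension exceeds twice the even
  one.

  In the remaining case, $X$ has the cohomology of
  $(S^e)^l \times (S^n)^b$ with $e$ even, $n$ odd and $e<n<2e$. By
  Proposition~\ref{prop:near}, we may apply
  Proposition~\ref{prop:main} with $\ff=0$, $h=0$, $L = \tau_{<n}A$ and
  $M = \tau_{\leq n}A$. This gives a subgroup of rank at least
  $r-b = r-k_o$ with a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
  Let $U = H^m(X;\Z)$, and let $V$ be the indecomposable quotient of
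  $H^n(X;\Z)$. These are lattices of ranks $a$ and $b$. Let $E_1$ be
  the kernel of the action of $E$ on $U$, and let $E_0$ be the kernel
  of the action of $E_1$ on $V$. Write $\sigma_1$ and $\sigma_2$ for
  the ranks of $E/E_1$ and $E_1/E_0$. An element of $E_0$ acts on the
  torsion-free ring $H^*(X;\Z)$ unipotently and with finite order, and
  therefore trivially.

  We first work over $E_1$. The transgression
  $f\colon H^m(X) \to H^{m+1}(E_1)$ is $E$-invariant, since $E$ acts on
  $\tau_{\leq m}A$ by $E_1$-equivariant maps which are the identity on
  $H^0(X)$. Thus $f$ vanishes on $J(U/pU)$, and by
  Lemma~\ref{lem:lattice} its image has dimension at most
  $a-\sigma_1$. The ideal $\ff$ of Example~\ref{exam:bottom} is
  therefore generated by $a-\sigma_1$ homogeneous elements. All
  cohomology in degrees below $n$ is generated by $H^m(X)$, so
  $\tau_{<n}A$ is $\ff$-split by Proposition~\ref{prop:split}(3).

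  Choose the basis of $E_1$ to extend a basis of $E_0$, and let $\ff_0$
  be the restriction of $\ff$ to $E_0$. Extending coordinates by zero
  turns a point for $E_0$ on $\ff_0$ into a point for $E_1$ on $\ff$.
  Let $J_1$ be the augmentation ideal of $\F E_1$. Put
  $M = \tau_{\leq n}A$, and let $L \subset M$ be the preimage of
  $J_1^2H^n(X)[-n]$ under the projection $M \to H^n(X)[-n]$. As an
  $E_0$-complex, $M/L$ is a shift of a trivial module. We claim that
  $L$ is $\ff_0$-split.

  Let $(B,\alpha)$ lie on $\ff_0$, and let $\gamma \in J_1^2$. By
  Lemma~\ref{lem:square}, applied to $E_1$, the endomorphism $\gamma$ of
  $M_\alpha$ vanishes on $(\tau_{<n}A)_\alpha$. It therefore factors as
  \[
    M_\alpha \to (B \otimes H^n(X))[-n] \to M_\alpha.
  \]
  On the middle term $z$ acts by zero, because $E_0$ acts trivially on
  cohomology. It follows that every class in $\gamma H^n(X)$, and hence
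  every class in $J_1^2H^n(X)$, is realized by a map
  $B[-n] \to M_\alpha$. Such a map factors through $L_\alpha$, since the
  cohomology of $M/L$ is concentrated in degree $n$. These maps, for a
  basis of $H^n(L)$, together with a splitting of
  $(\tau_{<n}A)_\alpha$, give a quasi-isomorphism from a sum of shifts
  of $B$ to $L_\alpha$. This proves the claim.

  The image of $H^n(L)$ in $V/pV$ is $J_1^2(V/pV)$. If $p \geq 5$, its
  dimension is at least $(p-3)\sigma_2 \geq \sigma_2$ by
  Lemma~\ref{lem:lattice}. If $p=3$, then $\sigma_2=0$ by hypothesis.
  In both cases we can choose $\sigma_2$ of the $b$ exterior generators
  of degree $n$ inside $H^n(L)$. The top class is then a product of
  classes from $H^*(L)$ and $b-\sigma_2$ classes from $H^*(M)$.
  Proposition~\ref{prop:main}, applied to $E_0$, gives a subgroup with
  a fixed point whose rank is at least
  \[
    (r-\sigma_1-\sigma_2) - (a-\sigma_1) - (b-\sigma_2) = r-a-b. \qedhere
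  \]
\end{proof}

\begin{rmk}
  With a third odd dimension, this argument would require the cochains
  to split through the middle dimension. We do not know how to arrange
  this with only one equation for each middle sphere.
\end{rmk}

\end{document}
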